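\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{que}[prop]{Question}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\KK{\mathbb{K}}
\def\X{\mathscr{X}}
\def\F{\mathcal{F}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\m{\mathfrak{m}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\dv{\operatorname{div}}
\begin{document}

\title[Multiplicative Series with Multiplicative Squares]{Multiplicative Series with Multiplicative Squares are Rational or Modular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a formal power series over $\C$ such that $f$ and $f^2$ both have multiplicative coefficients, up to normalization. We prove that $f$ is either a rational function or a holomorphic modular form of integral or half-integral weight on a congruence subgroup. Nothing is assumed about convergence, functional equations, or the shape of the Euler factors. This settles the qualitative form of a classification problem of Larsen.
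\end{abstract}
\maketitle

\section{Introduction}

The two-squares and four-squares theorems and the identity $E_4^2=E_8$ have a common feature: a generating function with multiplicative coefficients is squared, and the coefficients remain multiplicative. In each case the theory of modular forms explains the coincidence. We show that, apart from rational functions, there is no other explanation. Call $\sum_{n\ge0}a_nq^n$ \emph{multiplicative} if $a_1\ne0$ and $n\mapsto a_n/a_1$ is a multiplicative function on the positive integers.

\begin{thm}\label{main}
If $f\in\C[[q]]$ and $f^2$ are both multiplicative, then either $f$ is a rational function, or $f$ is the $q$-expansion of a holomorphic modular form of positive weight $k\in\frac12\Z$ on some $\Gamma_1(N)$.
\end{thm}

The set $\X$ of normalized solutions was introduced by Larsen \cite{L}. He proved that it is an affine variety, listed modular and rational points on it, and gave numerical evidence that the list is complete. Whether $\X$ has points of any other kind was left open, since the defining equations were too large to solve. Theorem~\ref{main} answers this question. It does not determine which weights and levels occur, so we do not prove that Larsen's list is complete; what remains is a problem about classical modular forms and periodic sequences.

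In the work of Duke, Ghate, and Johnson on products of eigenforms \cite{Du,Gh,J}, modularity is a hypothesis. Xiong \cite{X} used computer elimination to study products $E_{2k}g$ in which only one factor is known to be modular. Multiplicative series which are algebraic, or which satisfy a linear Mahler equation, are classified in \cite{BBC,BS}; modular forms do not arise there. Theorem~\ref{main} can be regarded as a converse theorem in which a second Euler product replaces all the analytic hypotheses. It is closest in spirit to the theorem of Cummins and Gannon \cite{CG} on series satisfying modular equations, but here the modular equations have to be produced.

The idea is to arrange the series $f((z+b)/2^n)$ on a binary tree. Multiplicativity at $2$ determines each generation from the earlier ones up to two parameters, and multiplicativity at an odd prime removes these parameters. We obtain an algebraic correspondence on a variety of finite, but unknown, dimension. The main task is to cut the dimension down. We deform the $q$-expansion over a full formal neighborhood in this variety and then show, by Newton polygons and the product formula, that the deformation only rescales $f$ and $q$ and shifts the constant term. This yields a correspondence on a curve, which can be uniformized. The only computer-assisted input is Larsen's theorem on sparse solutions.

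The paper is organized as follows. In \S2 we construct the correspondence, and in \S3 the deformation. In \S4 we show that the deformation has at most one essential parameter, and in \S5 that it has none. In \S6 we uniformize. In \S7 we treat the weight, the level, and the constant term.

\section{The Binary Tree}

Since $f^2$ has non-zero $q$ coefficient, we may normalize so that
$$f=\frac1{2t}+\sum_{n\ge1}a_nq^n,\qquad g=tf^2=\frac1{4t}+\sum_{n\ge1}b_nq^n,\qquad a_1=b_1=1.$$
Thus $b_n=a_n+t\sum_{0<i<n}a_ia_{n-i}$. \emph{From now on, $f$ is not rational.} A solution with $a_2=a_3=a_4=0$ is linear \cite[proof of Lemma~5.4, and Theorem~6.19]{L}, so
\begin{equation}\label{nonsparse}
(a_2,a_3,a_4)\ne(0,0,0).
\end{equation}

Let $\F$ be the field of Puiseux series in $q$, and let $\psi$ be the standard character of the finite adeles, with kernel $\hat\Z$. For $m\in\Q_{>0}$ and a finite adele $b$, define automorphisms of $\F$ by $\sigma_mq^n=q^{mn}$ and $\tau_bq^n=\psi(bn)q^n$. Then $\tau_b\sigma_m=\sigma_m\tau_{mb}$. Put $\sigma=\sigma_2$ and $T=\{\tau_b\mid b\in\Q_2\}$, so that $\F^T=\C$. Let
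$$M=\C(\tau\sigma^kf\mid\tau\in T,\ k\in\Z).$$
Let $U\sum c_nq^n=\sum c_{2n}q^n$, and put $F_j=U^jf$ and $G_j=U^jg$.

Let $u$ and $e$ be the odd and even parts of $f$. The odd part of $g$ is $w=2tue$, and
\begin{equation}\label{two}
f=\frac1{2t}+\sum_{k\ge0}a_{2^k}\sigma^ku,\qquad g=\frac1{4t}+\sum_{k\ge0}b_{2^k}\sigma^kw.
\end{equation}
If $[\,\cdot\,]$ denotes the part with exponents $\equiv2\pmod4$, it follows that
\begin{equation}\label{key}
[u^2]=2\Lambda\,\sigma u,\qquad\Lambda=\frac12+\sum_{i\ge2}\lambda_i\sigma^iu,\qquad\lambda_i=b_2a_{2^{i-1}}-a_2a_{2^i}.
\end{equation}

We have $u\ne q$. Indeed, otherwise all $\lambda_i$ vanish and $0=b_{15}=b_3b_5=4t^2a_2a_4$, and these conditions make $f$ a polynomial. We can therefore fix a power $Q>1$ of an odd prime $p$ with $a_Q\ne0$. \emph{If some power of $3$ will do, we take the least such power.} For $p\nmid r$,
\begin{equation}\label{odd}
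\sum_{\omega^{pQ}=1}\omega^{-rQ}u(\omega q)=Qa_Q\sum_{\omega^p=1}\omega^{-r}u(\omega q^Q).
\end{equation}
The substitutions occurring here form a set $S_0$ of maps $\tau_b$ and $\sigma_Q\tau_b$, with $b\in\Q_p/\Z_p$; we say they have degree $1$ and $Q$ respectively. Call $S\subset S_0$ \emph{connected} if it has no partition into two non-empty parts whose series $\gamma u$ span independent subspaces. In that case, if $(\epsilon_\gamma\gamma u)_{\gamma\in S}$, with $\epsilon_\gamma\in\C$, satisfies all the linear relations of $(\gamma u)_{\gamma\in S}$, then the $\epsilon_\gamma$ are equal.

\begin{lem}
The connected component $S$ of $1$ in $S_0$ contains $\sigma_Q$ and is stable under conjugation by $\sigma$.
\end{lem}

\begin{proof}
The relations \eqref{odd} split along components. Taking $r=1$ and comparing coefficients of $q^Q$, we see that every component contains both degrees. The group $\mu_{pQ}$ permutes the components, and $\mu_Q$ fixes the terms of degree $Q$. So either $S=S_0$, or $S$ consists of $\mu_Q$ and one substitution $q\mapsto\omega q^Q$. In the latter case, the relations for $r=1$ and $r=2$ give $\omega=1$.
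\end{proof}

Put $e'=e-1/2t$. Let $Z\subset\C^S\times\C^S$ be the variety of all $(A,B)$ such that
$$(\gamma e+A_\gamma,\ \gamma u^2-2A_\gamma\gamma e'+B_\gamma)_{\gamma\in S}$$
satisfies every polynomial relation over $\C$ satisfied by $(\gamma e,\gamma u^2)_{\gamma\in S}$.

\begin{lem}\label{isolated}
The origin is an isolated point of $Z$.
\end{lem}

\begin{proof}
Let $(A,B)$ be a map from a smooth curve $\mathcal C$ to $Z$ which vanishes at a point with local parameter $s$. Put $\Delta_\gamma=1+(B_\gamma-2A_\gamma\gamma e')/\gamma u^2\in\F(\mathcal C)$. For suitable square roots, $(\gamma u\sqrt{\Delta_\gamma})$ satisfies the linear relations of $(\gamma u)$. By connectedness, we may take all the roots to be $1$ at $s=0$. Square roots from different square classes of $\F(\mathcal C)$ are linearly independent, so each relation splits along square classes. Setting $s=0$ and using connectedness again, we find that all $\Delta_\gamma$ lie in one class.

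If $\gamma$ has degree $m$, then $\gamma u^2\Delta_\gamma=q^{2m}\varepsilon+B_\gamma(s)$ for a unit $\varepsilon$ of $\C[[q,s]]$. In each factorial ring $\C[[q^{1/N},s]]$, this is a square if $B_\gamma=0$ and a squarefree non-unit otherwise. Elements with different $m$ are not associates. As both degrees occur, all $B_\gamma$ vanish.

Thus $\Delta_\gamma=1-2A_\gamma\gamma y$, where $y=e'/u^2$. If $y$ is constant, the relation $e'=yu^2$ gives $A_\gamma=0$. If not, and some $A_\gamma\ne0$, then the zeros of $\Delta_\gamma$ are simple and form a generic fiber of $A_\gamma$. These zeros are common to all $\gamma\in S$. Hence $\C(A_1)=\C(A_{\sigma_Q})$, and evaluating at a zero gives $\C(y)=\C(\sigma_Qy)$. This is impossible, since the two fields have different $q$-adic value groups.
\end{proof}

The pairs $v=(n,b)$, with $n\ge0$ and $b\in\Z_2/2^n$, are the vertices of a rooted binary tree; $n$ is the \emph{depth}. Put $f_v=\tau_b\sigma^{-n}f$ and $\mathbf f_v=(\tau_b\gamma\sigma^{-n}f)_{\gamma\in S}$. Write the values at the two children of $v$ as $e_v\pm u_v$ and $\mathbf e_v\pm\mathbf u_v$. The averages of $f_v$ and $tf_v^2$ over depth $n$ are $F_n$ and $G_n$. By \eqref{two},
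\begin{equation}\label{tree}
f_v=F_n+\sum_{k<n}a_{2^k}\frac{f_{v_k}-f_{v_k^*}}2,\qquad
tf_v^2=G_n+t\sum_{k<n}b_{2^k}\frac{f_{v_k}^2-f_{v_k^*}^2}2,
\end{equation}
where $v=v_0,v_1,\dots$ is the path to the root and $*$ denotes the sibling. The same formulas hold coordinatewise for $\mathbf f_v$, with $\mathbf F_n=(\gamma F_n)$ and $\mathbf G_n=(\gamma G_n)$. Their shape is invariant under all automorphisms of the tree.

Put $K=\C(F_j,G_j\mid j\ge0)$ and $K_n=K(f_v\mid v\text{ of depth}\le n)$. By \eqref{tree}, $K_n/K$ is Galois, and its group acts faithfully on the tree of depth $n$. Moreover, $K_1=K(\sigma^{-1}u)$ and $\sigma^{-1}K_n\subset K_{n+1}$. Let $K^\sharp_n$ be generated by the polynomials in the $\mathbf f_v$ of depth $\le n$ which are invariant under all automorphisms of the tree, and put $K^\sharp=\bigcup K_n^\sharp$. Then $\gamma K\subset K^\sharp$ for $\gamma\in S$. An embedding over $K^\sharp$ permutes the $\mathbf f_v$ by an automorphism of the tree, which can be read off from any one coordinate. Hence
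\begin{equation}\label{same}
K^\sharp K_n=K^\sharp\,\gamma K_n\qquad(\gamma\in S).
\end{equation}

\begin{prop}\label{fg}
The fields $K^\sharp$ and $K$ are finitely generated, and $M$ is algebraic over $K$.
\end{prop}

\begin{proof}
We show that $K_{n+1}^\sharp=K_n^\sharp$ for large $n$. Consider an embedding over $K_n^\sharp$ of the field generated by the $\mathbf f_v$ of depth $\le n+1$. After relabeling by an automorphism of the tree, it fixes those of depth $\le n$. By \eqref{tree}, for $v$ of depth $n$ it then sends
$$(\mathbf e_v,\mathbf u_v^2)\longmapsto(\mathbf e_v+A,\ \mathbf u_v^2-2A\mathbf e'_v+B).$$
Here $(A,B)$ is independent of $v$; it records the change in $(\mathbf F_{n+1},\mathbf G_{n+1})$.

Up to a permutation of $S$, the pairs on the left are the images of $(\gamma e,\gamma u^2)_\gamma$ under $\tau_b\sigma^{-n-1}$, $b\in\Z_2$. Linearly independent series $y_i(q)$ give a matrix $(y_i(\zeta q))_{\zeta\in\mu_{2^n}}$ of full rank when $n$ is large. So, for large $n$, the pairs on the right satisfy the required relations for all $v$ if and only if $(A,B)\in Z$.

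These relations form a system of equations for $(\mathbf F_{n+1},\mathbf G_{n+1})$ which is defined over $K_n^\sharp$. By Lemma~\ref{isolated}, the actual solution is isolated. Hence it is algebraic over $K_n^\sharp$, and its conjugates are isolated too. Isolated points of $Z$ have coordinates in $\C$, so the conjugates of $\mathbf F_{n+1}$ differ by constants. Taking traces shows that $\mathbf F_{n+1}$, and then $\mathbf G_{n+1}$, is defined over $K_n^\sharp$. Thus $A=B=0$. By connectedness, $\mathbf u_v\mapsto\pm\mathbf u_v$, so the embedding fixes $K_{n+1}^\sharp$.

Finally, $M$ is the increasing union of the isomorphic fields $\sigma^j\bigcup_nK_n$.
\end{proof}

\begin{prop}\label{pcf}
There is a smooth affine model $X$ of $K$ whose normalization in every $K_n$ is \'etale over $X$.
\end{prop}

\begin{proof}
Choose smooth models $X,Y$ of $K,K^\sharp$ such that $1$ and $\sigma_Q$ induce smooth maps $\pi_1,\pi_2\colon Y\to X$. Let $P_n$ be the union of the prime divisors of $X$ which ramify in $K_n$ but not in $K_{n-1}$. By \eqref{same}, $\pi_1^{-1}P_n=\pi_2^{-1}P_n$. By \cite[Theorem~1.1]{BMT}, if infinitely many hypersurfaces have this property, there is a non-constant $y\in K$ with $y\pi_1=y\pi_2$. That means $y(q)=y(q^Q)$, which is absurd. So almost all $P_n$ are empty. Remove the others and apply purity.
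\end{proof}

\section{Deformations at the Cusp}

Let $M'$ be a compositum of finitely many fields $\sigma_m\tau_bM$. It is stable under $T$ and a power of $\sigma$, and it lies in a $\sigma$-stable field of the same kind. Let $I$ be the kernel of multiplication $\F\otimes_\C M'\to\F$, and put $J^n(M')=(\F\otimes_\C M')/I^{n+1}$. These jet algebras are finite-dimensional over $\F$. They embed in one another as $M'$ grows, and they are unchanged by algebraic extension of $M'$. The $\sigma_m$ and $\tau_b$ act diagonally on their union.

The principle behind the next result, that a second operator $\sigma_m$ forces regularity, appears for linear systems in \cite{Ro,SS}.

\begin{prop}\label{trivial}
Each $J^n(M')$ is spanned over $\F$ by $T$-invariant elements.
\end{prop}

\begin{proof}
We first show that, for large $j$,
\begin{equation}\label{three}
\sigma_3^jM\text{ is algebraic over a finite compositum of fields }\sigma_3^i\tau_bM,\quad0\le i<j,\ b\in\Q_3.
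\end{equation}
Write $f=\mu_0+\mu_1+\mu_2$ according to exponents modulo $3$. If some $a_{3^k}\ne0$ with $k\ge1$, then $\sigma_3^j\mu_1$ and $\sigma_3^j\mu_2$ lie in such a compositum; otherwise $\mu_0$ is constant. Likewise, either the images under $\sigma_3^j$ of $2\mu_0\mu_1+\mu_2^2$ and $2\mu_0\mu_2+\mu_1^2$ lie in it, or $\mu_0^2+2\mu_1\mu_2$ is constant. In three of the four cases, this makes $\sigma_3^jf$ algebraic. In the fourth, $\mu_0$ is constant and $\mu_2=0$. Then $0=b_{10}=b_2b_5=2t^2a_4$, contrary to \eqref{nonsparse}.

Choose a basis of a $\sigma$-stable $J^n(M')$, and let $\nu_0(\omega)$ be the least $q$-adic valuation of a coordinate of $\omega$. Put $\nu(\omega)=\lim2^{-k}\nu_0(\sigma^k\omega)$. This is independent of the choices, and $\nu-\nu_0$ is bounded. We have $\nu\sigma_m=m\nu$. Also $\nu\tau_b=\nu$ for $b\in\Q_3$, since the $b/2^k$ stay in a compact set. For a finite-dimensional space $E$ stable under $T$ and a power of $\sigma$, put
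$$\delta(E)=\sup\{\nu(\omega)-\nu(\tau_b\omega)\mid0\ne\omega\in E,\ b\in\Z_2\}\in[0,\infty).$$
Then $\delta(\sigma_3^i\tau_bE)=3^i\delta(E)$ for $b\in\Q_3$, and $\delta(E)=0$ if $E$ is spanned by invariants. Moreover, $\delta(E_1+E_2)\le\max\delta(E_i)$. Indeed, each $\omega$ can be written $\omega_1+\omega_2$ with $\nu(\omega_i)\ge\nu(\omega)-O(1)$, and applying this to $\sigma^k\omega$ makes the error arbitrarily small.

We now use induction on $n$; it suffices to treat $E=J^n(M)$. The jet algebra of a compositum is the sum of the jet algebras of its factors and $I^2/I^{n+1}$. By induction, the last is spanned by invariants. So \eqref{three} gives $3^j\delta(E)\le3^{j-1}\delta(E)$, whence $\delta(E)=0$. Conjugating by $\sigma$, we see that $\nu$ is $T$-invariant.

By Hilbert's Theorem 90, $E^{\hat\Z}$ is a $\C((q))$-form of $E$. The torsion group $\Q_2/\Z_2$ preserves the lattice $\nu\ge0$ in it. This lattice therefore has a basis of eigenvectors $\omega_i$, with characters $\psi(bs_i)$, $s_i\in\Z_2$. Since $\sigma\omega_i$ is again an eigenvector, the finite set of classes $s_i+\Z$ is stable under doubling. So the $s_i$ are rational, and the $q^{-s_i}\omega_i$ are invariant.
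\end{proof}

It follows that $\A(M')=\varprojlim J^n(M')^T$ is a ring of formal power series over $\C$ in $\operatorname{trdeg}M'$ variables. The map $y\mapsto1\otimes y$ is an equivariant embedding
$$\Phi\colon M'\longrightarrow\F\hat\otimes\A(M'),$$
which reduces to the inclusion modulo the maximal ideal $\m$. We write $dy$ for the linear term of $y\in\A(M')$. For $y\in M'$, the linear term of $\Phi(y)$ is the usual differential $dy$. Put $\A=\A(M)$. By $T$-equivariance, the expansions of $f$, $g$, and $\Lambda$ in \eqref{two} and \eqref{key} remain valid after applying $\Phi$, except for their constant terms.

For an odd prime $\ell$ and $\phi\in C_c^\infty(\Q_\ell)$, let $P_\phi=\int_{\Q_\ell}\hat\phi(b)\tau_b\,db$, normalized so that $P_\phi q^n=\phi(n)q^n$. If $\phi$ is supported in $\Z_\ell^\times$, then
\begin{equation}\label{proj}
P_{\phi(\cdot/\ell^i)}f=a_{\ell^i}\sigma_{\ell^i}P_\phi f.
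\end{equation}
The same holds for $u$, and for $g$ with $b_{\ell^i}$ in place of $a_{\ell^i}$.

\begin{prop}
We have $\Phi(f)\in\A[[q]]$.
\end{prop}

\begin{proof}
The exponents of $\Phi(u)$ are rational $2$-adic units. Call an exponent \emph{bad} if it is negative or not an integer. Suppose bad exponents first occur modulo $\m^{j+1}$. The bad part then has coefficients in $\m^j/\m^{j+1}$. Let $h\ne0$ be its component on one orbit of classes modulo $\Z$ under doubling, and let $n$ be the least exponent of $h$.

If $n>1$, the exponent $n+1$ occurs in $\Phi(u^2)$ but in no other term of the even part of the identity \eqref{two} for $g$. So $n<1$. By \eqref{key}, the bad terms of $[uh]$ agree with those of $\Lambda\sigma h+\sigma u\sum\lambda_i\sigma^ih$. Since $2n<n+1$, the leading term of $\Lambda\sigma h$ must cancel. This forces $n<0$ and $2n=2+2^in$, where $i$ is the largest index with $\lambda_i\ne0$. Thus $n=-1/(2^{i-1}-1)$. In particular, only one orbit occurs, and all exponents modulo $\m^{j+1}$ lie in $n\Z$.

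Let $Aq^n$ be the leading term of $h$, and apply \eqref{proj} to $u$ with $\ell=p$. No exponent $n/p^k$ with $k\ge1$ occurs, so $P_{\phi(\cdot/p^k)}(Aq^n)=0$. The exponent $Qn$ does not occur, so $P_\phi(Aq^n)=0$. Hence $Aq^n$ is $\Q_p$-invariant. The elements $\sigma^kA$ of the finite-dimensional space $\m^j/\m^{j+1}$ are then eigenvectors of $\Q_p$ with distinct characters, which is impossible.
\end{proof}

Write $\Phi(f)=C/2t+\sum_{n\ge1}A_nq^n$ and $W=A_1$. Put $C_k=\sigma^kC$, $W_k=\sigma^kW$, and $u_k=\Phi(\sigma^ku)$. The even part of \eqref{two} becomes
\begin{equation}\label{rec}
u_k^2=\sum_{i\ge1}t^{-1}(b_{2^i}C_{k+i}-a_{2^i}C_k)u_{k+i}+\sum_{i,j\ge1}\epsilon_{ij}u_{k+i}u_{k+j},
\end{equation}
with constants $\epsilon_{ij}\in\C$. Its leading coefficient gives
\begin{equation}\label{alpha}
\alpha_k:=t^{-1}(b_2C_{k+1}-a_2C_k)=W_k^2/W_{k+1}.
\end{equation}
All of $C_k,W_k,\alpha_k$ are $\equiv1\pmod\m$. By \eqref{rec}, $A_n\in\C[C_k,W_k^{\pm1}\mid k\ge0]$. Hence the $dC_k$ $(k\in\Z)$ and $dW$ span the cotangent space of $\A$.

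The map $y\mapsto q\frac{\partial}{\partial q}\Phi(y)$ extends to an $\F$-linear derivation of $\varprojlim J^n(M')$ commuting with the $\tau_b$. It induces a derivation $\vartheta$ of $\A(M')$ with $\vartheta C_k=0$ and $\vartheta W=W$. In particular, $W$ is transcendental over $\C(C_k\mid k\in\Z)$.

\begin{lem}\label{inv}
The $dC_k$ are $\Q_3$-invariant. If $Q$ is not a power of $3$, then $C=1$.
\end{lem}

\begin{proof}
For compact open $\Xi\subset\Z_3$, let $P_\Xi$ be the projector attached to its characteristic function. If $\Xi\subset\Z_3^\times$, the constant terms in \eqref{proj} give
$$P_{3^i\Xi}\,dC=a_{3^i}\sigma_{3^i}P_\Xi\,dC=b_{3^i}\sigma_{3^i}P_\Xi\,dC.$$
It therefore suffices to show that $P_\Xi\,dC=0$ for such $\Xi$. This is clear if $a_2\ne0$, since then $a_3\ne b_3$.

If $a_2=0$, then \eqref{alpha} gives $dC_{k+1}=2dW_k-dW_{k+1}$. By the $q$ coefficients in \eqref{proj}, the supports of $dW$ and $d(CW)$ meet $2+3\Z_3$ at most in $-1$. Since $\sigma$ doubles supports, $dW_0$, $dC_0$, $dW_2$, and $dC_2$ have finite support in $2+3\Z_3$. So do $dW_1$ and $dC_1$. Thus the finite-dimensional span of the $dC_k$ has finite support in $\Z_3^\times$. This support is stable under doubling, so it is empty.

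If $a_{3^i}=0$ for all $i\ge1$, then $P_{3\Z_3}f$ is constant, so $dC=0$. Then $\A=\C[[W-1]]$, and $\vartheta C=0$ gives $C=1$.
\end{proof}

Let $A_n'=CA_n+t\sum_{0<i<n}A_iA_{n-i}$ be the $q^n$ coefficient of $\Phi(g)$.

\begin{cor}\label{hat}
If $C\ne1$, there are a domain $\B\supset\A$, to which $\sigma$ extends, and a second $\sigma$-equivariant embedding $y\mapsto\hat y$ of $\A$ in $\B$, such that
$$A_Q=a_Q\hat W,\qquad A_Q'=b_Q\hat C\hat W.$$
If $a_3\ne0$, then $Q=3$; otherwise $A_3=0$.
\end{cor}

\begin{proof}
Let $M'$ be the compositum of the $\gamma M$, $\gamma\in S_0$. Let $\B$ be the ring of coinvariants of the finite group $(3Q)^{-1}\Z_3/\Z_3$ acting on $\A(M')$. It is a power series ring. The map $\A\to\B$ is injective on cotangent spaces: the $dC_k$ are invariant, and $\vartheta$ gives an invariant functional which kills them but not $dW$. So $\A\to\B$ is injective. The same holds for $\sigma_Q\A$, and we let $\hat y$ be the image of $\sigma_Qy$. The identities are the $q^Q$ coefficients of \eqref{odd} and of its analogue for $w$. The last claim follows in the same way from the relation with $3$ in place of $Q$.
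\end{proof}

\section{Reduction to the Case of a Curve}

\begin{prop}\label{curve}
The field $\KK=\C(C_k/C_0\mid k\ge0)$ is finitely generated, of transcendence degree at most $1$, and $\sigma\KK=\KK$.
\end{prop}

\begin{proof}
By Proposition~\ref{fg} and \eqref{tree}, $e$ is a rational function of the $\tau\sigma^kf$ with $k\ge1$. Taking constant terms after applying $\Phi$, we get $C_0\in\C(W_1,C_1,C_2,\dots)$. The transcendental element $W_1$ can be dropped. So $\sigma$ is an automorphism of $\KK(C_0)$. Once $\KK$ is known to be finitely generated, the increasing chain $\sigma^{-k}\KK$ in $\KK(C_0)$ stabilizes, and $\sigma\KK=\KK$.

If $C_0,C_1,C_2$ are linearly dependent, then $\KK=\C(C_1/C_0)$, and we are done. Assume they are independent; in particular, $\alpha_1/\alpha_0$ is not constant. The relation $A_4'=b_4C_2W_2$ reads
$$b_4C_2-a_4C_0=2tW_0A_3/W_2+ta_2^2\alpha_1.$$
If $a_3=0$, this is a linear relation, which is non-trivial by \eqref{nonsparse}. So $a_3\ne0$, and
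$$\eta_0:=W_0\hat W_0/W_2=(b_4C_2-a_4C_0-ta_2^2\alpha_1)/(2ta_3)$$
is a linear form in $C_0,C_1,C_2$. Put $\eta_1=\sigma\eta_0$. The relation $A_3'=b_3\hat C\hat W$ becomes
\begin{equation}\label{n3}
b_3\hat C_0=a_3C_0+2ta_2\alpha_0\alpha_1/\eta_0.
\end{equation}
Apply $t^{-1}(b_2\sigma-a_2)$, and use $\hat\alpha_0=\hat W_0^2/\hat W_1=\eta_0^2\alpha_2/(\eta_1\alpha_0)$. We obtain
\begin{equation}\label{star}
\alpha_2\eta_0(b_3\eta_0^2-2a_2b_2\alpha_0\alpha_1)=\eta_1\alpha_0^2(a_3\eta_0-2a_2^2\alpha_1).
\end{equation}
The forms $\alpha_0,\alpha_1,\eta_0$ take the value $1$ at $(1,1,1)$, so two of them are proportional only if they are equal.

\emph{Case 1: $\eta_0=\alpha_1$.} Comparing coefficients of $C_1$ gives $a_2(2a_3+a_2^2)=0$, so $a_3\ne2a_2^2$. Then \eqref{star} is a non-trivial polynomial equation for $\alpha_1/\alpha_0$, which is impossible.

\emph{Case 2: $b_3=0$.} Then \eqref{n3} says $\alpha_0\alpha_1=C_0\eta_0$. This determines $C_2\in\C(C_0,C_1)$, as desired, unless $C_2$ drops out. If it drops out, then $b_2=0$, so $\alpha_0=C_0$, and we are in Case~1.

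\emph{Case 3: $b_3\ne0$ and $\eta_0=\alpha_0$.} The coefficients of $C_1$ give $a_2^3=2a_3b_2$, so $a_2b_2\ne0$. Put $r=\alpha_1/\alpha_0$. By \eqref{star},
$$\sigma r=\mu(r):=\frac{a_3-2a_2^2r}{b_3-2a_2b_2r}.$$
This M\"obius map sends neither $0$ nor $\infty$ into $\{0,\infty\}$. We have $\hat r=\theta(r):=r\,\mu(\mu(r))/\mu(r)$, so $\theta$ commutes with $\mu$. As $\theta(\mu^{-1}(\infty))=0$, the value $\theta(\infty)=\mu(0)$ is finite. Hence $\mu(\mu(\infty))=0$, that is, $2a_2^3=a_3b_2$. This contradicts $a_2^3=2a_3b_2\ne0$.

\emph{Case 4: $b_3\ne0$ and $\eta_0\ne\alpha_0,\alpha_1$.} Write \eqref{star} as $\eta_1/\alpha_2=R(C_0,C_1,C_2)$. If neither $\eta_0$ nor $\alpha_1$ involves $C_2$, this determines $C_2\in\C(C_0,C_1)$. Otherwise the left side is a non-constant M\"obius function of $C_3$. Then $\KK=\C(C_0/C_1,C_2/C_1)$, and $\KK=\sigma\KK=\C(R,C_2/C_1)$. If the transcendence degree were $2$, then $R$ would have degree $1$ in $C_0$. But if $a_2\ne0$, then $R$ has a multiple pole along $\alpha_0=0$, and if $a_2=0$, then $R=(\eta_0/\alpha_0)^2$.
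\end{proof}

\section{Newton Polygons}

In this section we prove that the deformation is essentially trivial.

\begin{thm}\label{rigid}
There exist $\kappa,\lambda\in1+\m$ and $s\in\m$ such that
$$\Phi(f)=\kappa f(\lambda q)+s,\qquad\kappa=\alpha_0=\sigma\kappa,\qquad\sigma\lambda=\lambda^2,\qquad b_2\sigma s=a_2s.$$
\end{thm}

Put $r_k=\alpha_{k+1}/\alpha_k$ and $x_k=(W_k/\alpha_k)q^{2^k}$, so that $x_{k+1}=x_k^2/r_k$. By \eqref{rec},
$$u_k=\alpha_k\sum_{n\text{ odd}}\sigma^k(c_n)x_k^n,$$
where $c_1=1$ and each $c_n\in\KK$ is a polynomial in the $C_i/\alpha_j$ with $i,j\ge0$. If $\KK=\C$, the theorem follows at once. We therefore assume that $\KK$ is the function field of a smooth projective curve $D$.

For a place $v$ of $D$, let $v_k=v\circ\sigma^k$. Imitating the construction of canonical heights, put
$$h(v)=\sum_{k\ge0}2^{-k-1}v(r_k)\in\Q.$$
Then $2h(v)=v(r_0)+h(v_1)$.

\begin{lem}
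The function $h$ has finite support, so it is a $\Q$-divisor of degree $0$.
\end{lem}

\begin{proof}
We may assume that $r_0$ is not constant. Only finitely many orbits meet the support. On an infinite orbit, $h(v_k)$ is $0$ for $k\gg0$ and is of the form $c2^k$ for $k\ll0$. Let $\Omega$ be the finite set of classes in $\Q^\times/2^\Z$ which $h$ takes infinitely often. Define $\hat h$ in the same way as $h$, using $\hat r_k$. Since $\hat W=A_Q/a_Q$, we have $\hat r_0=r_0^Qy^2/\sigma y$ for some $y\in\KK^\times$. Hence $\hat h=Qh+\dv y$. On the other hand, $h$ and $\hat h$ are the pull-backs, under two finite maps, of the same function on the curve with function field $\C(r_0,r_1,\dots)$. So $Q\Omega=\Omega$, and $\Omega$ is empty.
\end{proof}

Fix $v$ and extend it to $\KK(C_0)$, with $v(C_0)=0$ if $C_0$ is transcendental over $\KK$. Put $|\cdot|=\exp(-v(\cdot))$. For $\xi\in\R$, let $\|\cdot\|_\xi$ be the Gauss norm for which
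$$-\log\|x_k\|_\xi=h(v_k)+2^k\xi\qquad(k\in\Z).$$
There is an integer $N$ such that, for all $k$, the logarithmic norm of each term of $u_k$ has the form
\begin{equation}\label{int}
a/N-2^kn\xi,\qquad a\in\Z,\ n\text{ odd}.
\end{equation}

\begin{lem}
Every $u_k$ converges for every $\xi>0$.
\end{lem}

\begin{proof}
We have $v(C_i/\alpha_j)=O(|i-j|+1)$. Induction on the coefficients in \eqref{rec} therefore shows that the leading term of $u_k$ dominates once $2^k\xi$ exceeds a constant. Call $\xi>0$ \emph{good} if the $u_k$ with $k\ge0$ converge, and so do the images under $\Phi$ of the regular functions on the model $X$ of Proposition~\ref{pcf}, away from $x_0=0$. Large $\xi$ are good. If $v$ has infinite orbit and $l\gg0$, then every $\xi>0$ is good for $v_l$, since all the coefficients concerned are $v_l$-integral.

If $\xi$ is good, all $\Phi(F_j)$ and $\Phi(G_j)$ converge. We show by induction that $u_{-n}$ converges for $n>0$. By \eqref{tree}, $u_{-n}^2$ converges. At a non-zero point of the disk, the order of vanishing defines a valuation of $K_{n-1}$ centered on $X$. It is unramified in $K_n$, so all zeros of $u_{-n}^2$ have even order. As the residue characteristic is zero, the square root converges.

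Let $\xi^*(v)<\infty$ be the infimum of the $\xi$ for which all $u_k$ converge. Then $\xi^*(v_1)=2\xi^*(v)$. This gives $\xi^*\le0$ on finite orbits. On infinite orbits, use $\xi^*(v_l)\le0$ for $l\gg0$.
\end{proof}

The square of a monomial of odd degree has degree $\equiv2\pmod4$. So \eqref{key} gives
\begin{equation}\label{norm}
\|u_k\|_\xi^2=\|u_{k+1}\|_\xi\cdot\max\Bigl(|\alpha_k|,\ \max_{\lambda_i\ne0}\|u_{k+i}\|_\xi\Bigr).
\end{equation}
Note also that $\|u_k\|_\xi\to0$ as $k\to+\infty$.

\begin{lem}\label{tie}
Let $\xi>0$ be rational, and suppose $m=\sup_k\|u_k\|_\xi$ is attained. Assume that either
\begin{itemize}
\item[(a)] it is attained at least twice, and $|C_k|<m$ for $k\ll0$; or
\item[(b)] $v$ has infinite orbit, and $|C_k|=m$ for $k\ll0$.
\end{itemize}
Then the $C_k$ satisfy a linear recurrence over $\C$.
\end{lem}

\begin{proof}
It suffices to find a recurrence for $(a_{2^k})$. For then $P(U)f$ is constant for some polynomial $P\ne0$, and we can apply $\Phi$ and take constant terms.

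By \eqref{int}, read $2$-adically, the set $\mathcal D$ of indices attaining $m$ is finite. Let a bar denote reduction modulo terms of norm $<m$. For large $k$, the reduction of $\Phi(\sigma^{-k}F_j)$ is $P_{k+j}$, where
$$P_k=\bar C_{-k}/2t+\sum_{i\in\mathcal D}a_{2^{i+k}}\bar u_i.$$
The $\bar u_i$ have disjoint sets of non-zero exponents, and the $P_k$ span a finite-dimensional space over $\C$. Let $J$ be the diameter of $\mathcal D$, or $1$ if $|\mathcal D|=1$.

Suppose $P_k$ and $P_{k+J}$ are independent for infinitely many $k$. Put $K^0=\C(F_j/F_0,G_j/F_0^2\mid j\ge0)$. The images of these generators under $\Phi$ are series in $x_0$ with coefficients in $\KK\cap\A$. Their differentials span a space of dimension at most $2$, so $\operatorname{trdeg}K^0\le2$. Consider the valuations $y\mapsto-\log\|\Phi(\sigma^{-k}y)\|_\xi$ of $K^0$, for these $k$. Under each of them, $y_1=F_J/F_0$ has transcendental residue, and $y_2=\sigma^{-1}u^2/F_0^2$ has positive value. So they all lie over the $y_2$-adic valuation of $\C(y_1,y_2)$, and two of them, say for $k<k'$, are equivalent. The sequences $(P_{k+j})_{j\ge0}$ and $(P_{k'+j})_{j\ge0}$ then satisfy the same linear relations. Thus the shift by $k'-k$ is a linear operator on their span, and we have a recurrence.

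Suppose instead that $P_k$ and $P_{k+J}$ are dependent for all large $k$. If $|\mathcal D|\ge2$, then $a_{2^k}a_{2^{k+2J}}=a_{2^{k+J}}^2$ for large $k$. The sequence is then eventually geometric on each class modulo $J$. If $\mathcal D=\{i\}$, we are in case (b), and $a_{2^{i+k}}=c\,\bar C_{-k}$ with $c$ independent of $k$. If $c=0$, we are done. Otherwise, compare the terms of $P_k^2$ whose exponents have $2$-adic valuation $i$ and $i+1$ with \eqref{two}. Both $b_{2^{i+k}}$ and $b_{2^{i+k+1}}$ are fixed non-zero multiples of $\bar C_{-k}^2$. So $(C_1/C_0)^2$ takes the same value at infinitely many places, contrary to $\KK\ne\C$.
\end{proof}

If the $C_k$ satisfy a linear recurrence, then $\max(|C_k|,\dots,|C_{k+l}|)$ is independent of $k$ for some $l$.

\begin{lem}\label{nobreak}
The leading term of $u_0$ dominates for all $\xi>0$.
\end{lem}

\begin{proof}
Otherwise the convex function $\log\|u_0\|_\xi$ has a break at some $\xi_0>0$. Let $\delta_k\ge0$ be the jump in slope of $\log\|u_k\|_\xi$ at $\xi_0$. By \eqref{norm}, $\delta_k\ge\delta_{k+1}/2$, so $\delta_k>0$ for $k\le0$. By \eqref{int}, $\delta_k\xi_0\in\frac1N\Z$. It therefore suffices to prove that $\delta_k\to0$ as $k\to-\infty$.

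Suppose $v$ has period $n$, and put $\mu=|\alpha_n/\alpha_0|$. Then
\begin{equation}\label{per}
\|u_{k+n}\|_\xi=\mu\|u_k\|_{2^n\xi}.
\end{equation}
If $\mu>1$, then $|C_k|\to0$ as $k\to-\infty$. By \eqref{norm}, $\sup_k\|u_k\|_\xi$ is, locally in $\xi$, a maximum over finitely many $k$. By \eqref{per}, the maximizing index varies with $\xi$. So at some $\xi$ it is not unique, and this $\xi$ is rational by \eqref{int}. Lemma~\ref{tie}(a) now contradicts $|C_k|\to0$.

Thus $\mu\le1$. Descending induction in \eqref{norm} gives $\|u_k\|_\xi\le\sup_{i\ge k}|\alpha_i|<\infty$ for all $\xi>0$. By \eqref{int}, each $u_k$ has only finitely many breaks. By \eqref{per}, $\delta_k=0$ for $k\ll0$.

Suppose $v$ has infinite orbit. Then $|C_k|=|\alpha_k|$ has a constant value $m$ for $k\ll0$. We claim that $\|u_k\|_\xi<m$ for all $k$ and all $\xi>0$. If not, by \eqref{norm} there is a $\xi>0$ at which the maximum over $k$ is exactly $m$, and this $\xi$ is rational. Lemma~\ref{tie}(b) then gives $|\alpha_k|\le m$ for all $k$. Descending induction in \eqref{norm} yields $\|u_k\|_\xi<m$, a contradiction. The claim and \eqref{norm} give $\delta_k=\delta_{k+1}/2$ for $k\ll0$.
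\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Lemma~\ref{nobreak}, $v(c_n)+(n-1)h(v)\ge0$ for all $v$. Summing over $v$ gives $\dv c_n=-(n-1)h$ whenever $c_n\ne0$. Put $y=(c_Q/a_Q)^{1/(Q-1)}\in1+\m$. Comparing divisors and values modulo $\m$, we get $c_n=a_ny^{n-1}$ and $\sigma y=r_0y^2$. With $\kappa=\alpha_0/y$ and $\lambda=yW/\alpha_0$, this says
$$\Phi(u)=\kappa u(\lambda q),\qquad\sigma\lambda=\lambda^2,\qquad\sigma\kappa=\kappa/y.$$

If all $\lambda_i$ vanish, then $\Lambda$ is constant. The constant term of $\Phi(\Lambda)$ is $\alpha_0/2$, so $\alpha_0=1$ and $h=0$. If $\lambda_i\ne0$, then \eqref{key} gives $\kappa^2=\sigma\kappa\cdot\sigma^i\kappa$, and so
$$2h(v_k)+h(v_{k+1})+\dots+h(v_{k+i-1})=0\qquad(k\in\Z).$$
The polynomial $(Y^i+Y-2)/(Y-1)$ has no root on the unit circle, and $h$ is bounded. So again $h=0$. Hence $y=1$. Finally, put $s=(C-\kappa)/2t$ and use \eqref{alpha}.
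\end{proof}

\section{Uniformization}

Put $\varphi=b_2f-a_2Uf=\frac12+O(q)$. By Theorem~\ref{rigid}, $\Phi(F)=\kappa F(\lambda q)$ for every $F\in\C[U]\varphi$ and for every $F=\tau\sigma^ju$ with $\tau\in T$. Let $L$ be the algebraic closure of $\C(u/\varphi)$ in $\F$. An element $y$ of a field $M'$ lies in $L$ if and only if $dy\in\F\,d\lambda$. So $L$ contains all ratios of the series $F$ just mentioned, and it is stable under $T$ and $\sigma$. Moreover,
\begin{equation}\label{ds}
f/\varphi\in L\iff ds=0.
\end{equation}

Put $L_n=K_n\cap L$. Since $u_v/\varphi\in L$, we have $K_n=KL_n$. Hence $L_n/L_0$ is Galois, with the same group as $K_n/K$. Let $X_n$ be the smooth projective curve with function field $L_n$. The function $\sigma^{-1}u^2/\varphi^2\in L_0$ has a simple zero at the point $q=0$, and the tower is infinitely ramified there.

\begin{lem}\label{translate}
For $\gamma\in S$, we have $\gamma L=L$ and $\gamma u/u\in L$. If $ds\ne0$, there is a character $\chi$ of $\langle2,Q\rangle$, with $\chi(2)=a_2/b_2\ne1$, such that $\sigma_mf-\chi(m)f\in uL$.
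\end{lem}

\begin{proof}
If $\gamma L\ne L$, some divisorial valuation of $K^\sharp$ is trivial on $\gamma L_0$ and lies over the point $q=0$ of $X_0$. By \eqref{same}, the tower $K^\sharp L_n$ would be both unramified and infinitely ramified there. So $\gamma L=L$. Now $d(\gamma u)\equiv\gamma u\cdot\gamma d\kappa$ modulo $\F\,d\lambda$. Connectedness of $S$ gives $\gamma d\kappa\equiv d\kappa$, so $\gamma u/u\in L$.

If $ds\ne0$, then $a_2b_2\ne0$ and Corollary~\ref{hat} applies. Its first identity gives $d\kappa+Q\,d\lambda=d\hat\kappa+d\hat\lambda$. Separating the eigenvalues of $\sigma$, we get $d\hat\kappa=d\kappa$ and $d\hat\lambda=Q\,d\lambda$. The second identity then gives $a_Q\,ds=b_Q\,d\hat s$. By Lemma~\ref{inv}, $ds$ and $\sigma_Qds$ are $\Q_3$-invariant, so this holds before passing to coinvariants. Take $\chi(Q)=a_Q/b_Q$.
\end{proof}

The appeal to Margulis's theorem in the next proof follows Mochizuki \cite{Mc}. From now on, $q=\exp(2\pi iz)$.

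\begin{prop}\label{lattice}
The field $L_0$ is the field of modular functions of a group $\Gamma\subset\PGL_2^+(\Q)$ commensurable with $\PSL_2(\Z)$. The field $L_1$ has degree $2$ over both $L_0$ and $\sigma^{-1}L_0$.
\end{prop}

\begin{proof}
We first show that $L_0\not\subset\C(q)$. A series is \emph{$m$-Mahler} if its images under the powers of $\sigma_m$ are linearly dependent over $\C(q)$. An algebraic Mahler series is rational \cite[Theorem~5.1.7]{Ni}, and so is a series which is both $2$-Mahler and $Q$-Mahler \cite{AB}. Suppose $L_0\subset\C(q)$. Then $L_1=L_0\,\sigma^{-1}L_0\subset\C(q^{1/2})$, so $\sigma\varphi/\varphi$ and $u/\varphi$ are rational. Now $\sigma_Qu/u$ is algebraic and $2$-Mahler, hence rational. So $u$ and $\varphi$ are rational. If $ds=0$, then $f\in\varphi L_0$ is rational. If not, $f$ is $2$-Mahler, because $\sigma\varphi=b_2\sigma f-a_2(f-u)$. Then the algebraic series $\sigma_Qf-\chi(Q)f$ is rational, and again so is $f$. Both conclusions contradict our hypothesis.

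By Proposition~\ref{pcf}, the tower $(X_n)$ is ramified over finitely many points of $X_0$. Its ramification indices, possibly infinite, make $X_0$ and $X_1$ into orbifolds, and $\pi\colon X_1\to X_0$ is an orbifold covering of degree $2$. The inclusion $\sigma^{-1}L_0\subset L_1$ defines a second map $c\colon X_1\to X_0$, of degree $\delta$. Since $\sigma^{-1}L_n\subset L_{n+1}$, the index at $c(y)$ divides the index at $y$ times the local degree of $c$. If $\epsilon$ is the orbifold Euler characteristic of $X_0$, the Riemann--Hurwitz formula gives $2\epsilon\le\delta\epsilon$, with equality only if $c$ is an orbifold covering. The tower is infinite, so $\epsilon\le0$. Thus either $c$ is a covering or $\delta=1$.

If $\delta=1$, then $\sigma$ induces a self-map of $X_0$ of degree $2$ with a ramified fixed point. So $L_0=\C(y)$, with $y=q^{-1}+\cdots$ and $\sigma y=y^2+a$. The curve with function field $\C(y,\sigma_Qy)$ also has such a self-map, so it too is rational. On it, the poles of $y$ and of $\sigma_Qy$ form totally invariant finite sets. If there were a pole other than $q=0$, the self-map would be the squaring map and the field would be $\C(q)$. So $\sigma_Qy$ is a polynomial in $y$ of degree $Q$, and this polynomial commutes with $Y^2+a$. By the theorem of Julia and Ritt \cite{Ri}, $a\in\{0,-2\}$. Then $y=q^{-1}$ or $y=q^{-1}+q$, which we have excluded.

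So $\pi$ and $c$ are both coverings, and the correspondence lifts to an automorphism of the universal cover fixing the cusp $q=0$. The canonical parameter $q'\in q\C[[q]]^\times$ at this cusp therefore satisfies $\sigma q'\in\C q'^2$. Hence $q'\in\C q$. If $\epsilon=0$, then $X_0$ is $\C^\times$ or its quotient by an involution, so $L_0\subset\C(q)$. Thus $\epsilon<0$ and $\delta=2$. The universal cover is a half-plane $\Im z>y_0$ preserved by $z\mapsto z/2$, so it is $\HH$.

The commensurator of the uniformizing lattice $\Gamma$ contains $z\mapsto z+1$ and $z\mapsto2z$, so it is not discrete. By Margulis's commensurator theorem \cite[Chapter~IX]{Ma}, $\Gamma$ is arithmetic. Having a cusp at $\infty$, it is conjugate by an affine map to a group commensurable with $\PSL_2(\Z)$. That map carries $z\mapsto z+1$ and $z\mapsto2z$ into $\PGL_2(\Q)$, so it is rational.
\end{proof}

\begin{prop}\label{form}
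The space $\C[U]\varphi$ is finite-dimensional. It consists of holomorphic modular forms on $\Gamma$ of a fixed real weight $k>0$, with a fixed unitary multiplier system.
\end{prop}

\begin{proof}
Let $E$ be a subspace of $\C[U]f$ or $\C[U]g$ whose ratios lie in $L_0$. By \eqref{two}, $E\cap\C[[q^{2^j}]]$ has codimension at most $j$ in $E$. If $\dim E=\infty$, then for each $j$ some non-constant element of $L_0$ has period $2^{-j}$. So $\Gamma$ and $z\mapsto z+2^{-j}$ generate a discrete group, which contradicts Shimizu's lemma for large $j$. Thus $\C[U]\varphi$, and hence $\C[U]f$, is finite-dimensional. Now
\begin{equation}\label{Phig}
\Phi(g)=\kappa^2g(\lambda q)+2t\kappa sf(\lambda q)+ts^2.
\end{equation}
So $\varphi^2L_0$ contains a subspace of finite codimension in $\C[U]g$, and $\C[U]g$ is finite-dimensional too.

At the root $o$ of the tree,
$$u_o^2=G_1/t-F_1^2,\quad\sigma^{-1}F_j=F_{j+1}+a_{2^j}u_o,\quad\sigma^{-1}G_j=G_{j+1}+2tb_{2^j}F_1u_o.$$
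By induction, $|u_v|\le\max_j(|F_j|,|G_j|^{1/2})$ for every vertex $v$ and every absolute value trivial on $\C$. Hence
$$\mathfrak d=\sup_v\bigl(-\dv(u_v/\varphi)\bigr)$$
is a real divisor on $X_0$, with finite support. Put $R=\sigma^{-1}\varphi/\varphi\in L_1$. Restricting to the subtree below one child gives $c^*\mathfrak d\le\pi^*\mathfrak d+\dv R$. The degrees agree, so equality holds.

Let $\Delta_\Gamma$ be a product of translates of the discriminant which is modular on $\Gamma$. Multiply a suitable real power of $|\Delta_\Gamma|$ by the exponential of a Green's function on $X_0$. This gives a function $H$ on $\HH$ which transforms like the modulus of a form of some real weight $k$ and has divisor $\mathfrak d$, with $\log H$ harmonic elsewhere. Then $H(z/2)/(H(z)|R(z)|)$ is constant. Near $q=0$, write $H=|q^ay(q)|$ with $y$ a unit. This identity forces $a=0$ and $y\in\C\varphi$.

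So $\varphi$ converges near $q=0$. The equation $\varphi(z/2)=R(z)\varphi(z)$ extends it meromorphically to $\HH$, and $|\varphi|$ is proportional to $H$. Thus $\varphi$ is a meromorphic form of weight $k$ with divisor $\mathfrak d$. By the definition of $\mathfrak d$, the non-constant form $u$ is holomorphic, including at the cusps. So $k>0$, and the coefficients of $u$ have polynomial growth. Since $(a_{2^j})$ is linearly recurrent, the same is true of every element of $\C[U]f$. The proposition follows.
\end{proof}

\section{Weight, Level, and Constant Term}

\begin{prop}\label{cong}
We have $k\in\frac12\Z$, and $\C[U]\varphi\subset M_k(\Gamma_1(N))$ for some $N$.
\end{prop}

\begin{proof}
Let $\Gamma'$ be the conjugate of $\Gamma$ corresponding to $\sigma^{-1}L_0$, and let $\Gamma''$ be the common subgroup of index $2$ corresponding to $L_1$. Tildes will denote inverse images in the universal cover of $\SL_2(\R)$.

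The multiplier is a character of $\tilde\Gamma$ whose pull-backs under the two embeddings of $\tilde\Gamma''$ agree. If it had infinite order, some non-zero homomorphism $\tilde\Gamma\to\R$ would have the same property. Such a homomorphism is given by the imaginary parts of the periods of $\omega=a\,d\log\Delta_\Gamma+\omega_0$, corrected by the automorphy factor. Here $a\in\R$, and $\omega_0$ is a differential on $X_0$ with at most simple poles at the cusps and real residues. Then $c^*\omega-\pi^*\omega$ is a differential on $X_1$ with real residues and real periods, so it vanishes. Its $q$-expansion gives $\omega=0$, a contradiction. So $k\in\Q$ and the multiplier has finite order.

Hence $\Gamma$ lifts, as operators fixing $\varphi$, to a finite central extension of $\PGL_2^+(\Q)$ acting in weight $k$. Let $\mathcal G$ be generated by this lift and a lift of $z\mapsto2z$. The closure $\bar\Gamma$ in $\PGL_2(\Q_2)$ is compact and open, so it is not normalized by $z\mapsto2z$. Thus neither of $\bar\Gamma$, $\bar\Gamma'$ contains the other, and $\Gamma''=\Gamma\cap\bar\Gamma'=\bar\Gamma\cap\Gamma'$. This has two consequences.

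First, $\mathcal G$ has a completion $\hat{\mathcal G}$ containing $\bar\Gamma$ as an open subgroup. Second, $\mathcal G$ normalizes the subgroup of the adelic closure of $\Gamma$ consisting of elements trivial at $2$. So $\mathcal G$ is bounded in the adelic group away from $2$. It follows that the image of $\mathcal G$ is commensurable with $\PSL_2(\Z[1/2])$. Also, $\hat{\mathcal G}\to\PGL_2(\Q_2)$ has finite kernel, and its image contains $\PSL_2(\Q_2)$.

By Moore \cite{Mo}, the double cover $\mathrm{Mp}_2(\Q_2)$ is the universal topological central extension of $\SL_2(\Q_2)$. Applying this to the centralizer of the finite kernel, we get a continuous lift $\iota\colon\mathrm{Mp}_2(\Q_2)\to\hat{\mathcal G}$. Let $\Sigma$ be the inverse image of $\SL_2(\Z[1/2])$ in $\widetilde{\SL_2(\R)}\times\mathrm{Mp}_2(\Q_2)$; it is an extension by $\Z\times\Z/2$. A subgroup of finite index maps to $\hat{\mathcal G}$ in two ways, through the action in weight $k$ and through $\iota$. The two maps agree on a subgroup $\Sigma'$ of finite index.

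The group $\SL_2(\Z[1/2])$ has the congruence subgroup property \cite{Se}. So by Deligne's theorem \cite{De}, every subgroup of finite index in $\Sigma$ contains the kernel of the sum map $\Z\times\Z/2\to\Z/2$. In particular, $(2,0)$ acts trivially in weight $k$, which means that $2k\in\Z$. Moreover, for suitable $N$, each element of $\Gamma(N)$ has a lift to $\Sigma'$ whose second coordinate is close to $1$, and such a lift fixes $\varphi$. The same argument applies to $\sum q^{n^2}$ on $\Gamma_1(8)$. So in half-integral weight the multiplier is the theta multiplier, after enlarging $N$.
\end{proof}

It remains to exclude the possibility that $f$ behaves like $E_2$.

\begin{prop}\label{gauge}
We have $ds=0$.
\end{prop}

\begin{proof}
Suppose not. We first show that $\chi(2)$ is an algebraic integer. By \eqref{Phig}, $a_{2^j}=\chi(2)^jb_{2^j}$. Let $P$ be the minimal polynomial of the sequence $(b_{2^j})$, so that $P(U)g$ is constant. The constant term of its differential gives
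$$P(1)\,d\kappa+2tP(\chi(2)^{-1})\,ds=0.$$
As $k>0$, we have $u\notin L$, so $d\kappa\ne0$. Since $d\kappa$ and $ds$ have different eigenvalues under $\sigma$, we get $P(1)=0$. Thus $\chi(2)$ is an eigenvalue of $U$ on $\C[U]f$. Unless $\chi(2)=\chi(2)^{-1}$, it is an eigenvalue on $\C[U]\varphi$. Such eigenvalues are algebraic integers, because for $8\mid N$ the operator $U$ preserves the lattice of forms with integral coefficients in $M_k(\Gamma_1(N))$ (see \cite{SSt} for half-integral weight).

Let $x\in\Q$ have denominator prime to $6$. Let $m$ be a power of $2$ or of $Q$ which is $\equiv1$ modulo that denominator. Put $z'=-1/(z-x)$ and $h(z')=(z-x)^kf(z)$. By Lemma~\ref{translate}, $f(mz)-\chi(m)f(z)$ is a holomorphic form on some subgroup of finite index. Since $f(mz)=f(x+m(z-x))$, the function
$$\mathcal L_mh=h(z'/m)-m^k\chi(m)h(z')$$
is a Fourier series with non-negative exponents.

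For $m$ a power of $2$, iteration gives a convergent Fourier series $h_0$, without constant term, such that $\mathcal L_m(h-h_0)$ is constant. The operators commute, so the same is then true for a power of $Q$. Thus the derivative of $h-h_0$ is an eigenfunction of two multiplicatively independent dilations, and
$$h=h_0+A+Bz'^\rho\quad(\rho\ne0),\qquad\text{or}\qquad h=h_0+A+B\log z'\quad(\rho=0).$$
If $B\ne0$, then $\chi(m)=m^\varsigma$ for all these $m$, where $\varsigma=-k-\rho$. So $\rho$ may be taken independent of $x$.

For a vertex $v$ of depth $n$, put $R_v=f_v-\chi(2)^{-n}f\in\varphi L_n$. The group $\Gamma$ permutes the $R_v$ through its Galois action on the tree. Let $m=2^n$ be as above, and let $v$ be the vertex given by the map $\delta_x\colon z\mapsto x+(z-x)/m$. Then $h_0$ is the limit, as $n\to\infty$, of the non-constant Fourier part of $-\chi(m)(z-x)^kR_v$.

We may assume $6\mid N$ and $\Gamma(N)\subset\Gamma$. Let $\beta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma(N)$ with $c\ne0$, and let $x\in\Z$. If $m\equiv1\pmod{cx+d}$, then $\delta_{\beta x}\beta\delta_x^{-1}\in\Gamma(N)$. Hence $f|\beta$ and $f$ have the same $h_0$ at $x$. So for \emph{every} integer $x$, the function $F=f|\beta-f$ has the form
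$$F=A(z-x)^{-k}+(z-x)^\varsigma\bigl(B+B'(cz+d)^\rho\bigr),$$
or, if $\rho=0$, the form $(z-x)^{-k}(A+B\log(z-x)+B'\log(cz+d))$. The constants may depend on $x$.

By comparing different $x$, we see that every branch of $F$ is holomorphic at every integer. This forces $F=0$ if $\rho=0$ or $\varsigma\notin\Z$. Suppose $F\ne0$; then $\varsigma\in\Z$ and $(B,B')\ne(0,0)$. If $\varsigma<0$, then $\chi(2)$ is not an algebraic integer. If $\varsigma>0$, then $A=0$ and $F$ vanishes at every integer, which is impossible. If $\varsigma=0$, then $A=0$, and also $B=0$, since at an integer $x$ we may take $m=2$, and $\chi(2)\ne1$. So $F=B'(cz+d)^{-k}$. Then $f|\beta^{-1}-f$ is a non-zero constant, contrary to the same statement for $\beta^{-1}$.

Thus $f$ is modular on $\Gamma(N)$. So $f/\varphi\in L$, which contradicts \eqref{ds}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $f$ is not rational, then $f/\varphi\in L_0$ by Proposition~\ref{gauge} and \eqref{ds}. By Proposition~\ref{cong}, $f$ transforms as a form of weight $k\in\frac12\Z$ on some $\Gamma_1(N)$. Its coefficients have polynomial growth by the proof of Proposition~\ref{form}, so it is holomorphic on $\HH$ and at the cusps.
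\end{proof}

The tables in the appendix to \cite{L}, and the results of \cite{X}, suggest two variants which the method above does not reach.

\begin{que}
Is every solution over $\bar{\mathbb F}_p$, for $p$ odd, a rational function or a modular form modulo $p$?
\end{que}

\begin{que}
If $f_1$, $f_2$, and $f_1f_2$ are multiplicative, must $f_1$ and $f_2$ be rational or quasimodular?
\end{que}

\begin{thebibliography}{BMT}
\bibitem[AB]{AB} B. Adamczewski and J. Bell, A problem about Mahler functions, \emph{Ann. Sc. Norm. Super. Pisa} 17 (2017).
\bibitem[BBC]{BBC} J. Bell, N. Bruin, and M. Coons, Transcendence of generating functions whose coefficients are multiplicative, \emph{Trans. Amer. Math. Soc.} 364 (2012).
\bibitem[BMT]{BMT} J. Bell, R. Moosa, and A. Topaz, Invariant hypersurfaces, \emph{J. Inst. Math. Jussieu} 21 (2022).
\bibitem[BS]{BS} J. Bell and D. Smertnig, Mahler series with multiplicative coefficient sequences, arXiv:2603.23456.
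\bibitem[CG]{CG} C. Cummins and T. Gannon, Modular equations and the genus zero property of moonshine functions, \emph{Invent. Math.} 129 (1997).
\bibitem[De]{De} P. Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques, \emph{C. R. Acad. Sci. Paris} 287 (1978).
\bibitem[Du]{Du} W. Duke, When is the product of two Hecke eigenforms an eigenform?, in \emph{Number Theory in Progress}, de Gruyter, 1999.
\bibitem[Gh]{Gh} E. Ghate, On products of eigenforms, \emph{Acta Arith.} 102 (2002).
\bibitem[J]{J} M. Johnson, Hecke eigenforms as products of eigenforms, \emph{J. Number Theory} 133 (2013).
\bibitem[L]{L} M. Larsen, Multiplicative series, modular forms, and Mandelbrot polynomials, with an appendix by A. Larsen, arXiv:1908.09974.
\bibitem[Ma]{Ma} G. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.
\bibitem[Mc]{Mc} S. Mochizuki, Correspondences on hyperbolic curves, \emph{J. Pure Appl. Algebra} 131 (1998).
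\bibitem[Mo]{Mo} C. Moore, Group extensions of $p$-adic and adelic linear groups, \emph{Publ. Math. IH\'ES} 35 (1968).
\bibitem[Ni]{Ni} K. Nishioka, \emph{Mahler Functions and Transcendence}, Lecture Notes in Math. 1631, Springer, 1996.
\bibitem[Ri]{Ri} J. Ritt, Permutable rational functions, \emph{Trans. Amer. Math. Soc.} 25 (1923).
\bibitem[Ro]{Ro} M. Rovinsky, Semilinear representations of PGL, \emph{Selecta Math.} 11 (2005).
\bibitem[SS]{SS} R. Sch\"afke and M. Singer, Consistent systems of linear differential and difference equations, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem[Se]{Se} J.-P. Serre, Le probl\`eme des groupes de congruence pour $\SL_2$, \emph{Ann. of Math.} 92 (1970).
\bibitem[SSt]{SSt} J.-P. Serre and H. Stark, Modular forms of weight $1/2$, in Lecture Notes in Math. 627, Springer, 1977.
\bibitem[X]{X} B. Xiong, Products of Eisenstein series with multiplicative power series, arXiv:2511.01436.
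\end{thebibliography}
\end{document}
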